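# The focusing cubic NLS without decay: global well-posedness in $M^{\infty,q}$ and the sharp growth rate of the amplitude

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the focusing cubic Schrödinger equation on the line is globally well-posed in the modulation spaces $M^{\infty,q}$, $1\le q\le2$, for data of any size. These spaces impose no spatial decay. For data in $M^{\infty,1}$, in particular for bounded $C^s$ data with $s>1$, the solution satisfies $\|u(t)\|_{L^\infty}\le C(1+|t|)$. This rate is optimal: there is a bounded real-analytic datum with $\|u(t)\|_{L^\infty}\ge t$ for all $t\ge1$.

## 1. Introduction

We study
$$
iu_t+u_{xx}+2|u|^2u=0,\qquad u(0)=u_0,\qquad x\in\mathbb R, \tag{NLS}
$$
for data that neither decay nor are periodic. The conserved mass and energy are then infinite, and do not prevent mass from accumulating in one place. Dodson, Soffer and Spencer [DSS] raised the problem of global existence for bounded data, and proved polynomial growth bounds for lattice and regularized models.

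Let $D=-i\partial_x$, and fix a real $\chi\in C_c^\infty(-1,1)$ with $\sum_k\chi(\cdot+k)=1$. Put
$$
\Pi_k=\chi(D/2+k),\qquad \alpha_k(f)=\|\Pi_kf\|_{L^\infty},\qquad \|f\|_{M^q}=\|\alpha(f)\|_{\ell^q(\mathbb Z)} .
$$
Thus $M^q$ is the modulation space $M^{\infty,q}$. If $f$ lies in the Hölder space $C^s_b$ or the uniformly local Sobolev space $H^s_{\rm ul}$, then $\alpha_k(f)=O(|k|^{-s})$, so $f\in M^q$ when $s>1/q$. The space $M^1$ contains all absolutely convergent sums of plane waves. The space $M^2$ contains $L^2(\mathbb R)$ and all periodic $L^2_{\rm loc}$ functions, of any period.

### Previous results

- Kotani, Wang, Xu and Zhang [KWXZ], building on [Ko, Z], construct global solutions for $W^{5,\infty}$ data and either sign of the nonlinearity. They prove global well-posedness in the space with norm $\sum_k(1+|k|)^5\alpha_k$. Their bounds come from compactness and, as they note, give no explicit growth law. This is the best result I know for the focusing equation with general non-decaying data.
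- Klaus [K2] proves global well-posedness in $M^1$ for the *defocusing* equation. He explains that his argument does not give the focusing analogue.
- For the defocusing equation, Klaus and Kunstmann [KK] treat $H^1(\mathbb R)+H^s(\mathbb T)$ with $s>3/2$.
- For $M^{p,q}$ with $p<\infty$, see [OW, K1]. I know of no earlier well-posedness result in $M^{\infty,q}$ with $q>1$.

### New results

For a compact interval $I$, define $X^q(I)\subset C(I;M^q)$ by
$$
\|u\|_{X^q(I)}=\Big\|\,\|e^{-it\partial_x^2}\Pi_ku\|_{C^{1/2}(I;L^\infty)}\Big\|_{\ell^q_k}.
$$
Lemma 4 shows that the Duhamel integral extends continuously from band-limited functions to $X^q$. A *solution* is an element of $X^q$ satisfying Duhamel's formula in this sense. So the nonlinearity is a limit of frequency truncations, as in [Ch]. For $q=1$ it is the ordinary product.

**Theorem 1.** *Let $1\le q\le2$. Every $u_0\in M^q$ has a unique solution of (NLS) that belongs to $X^q(I)$ for all compact $I$. The map $u_0\mapsto u\in X^q(I)$ is Lipschitz on bounded sets. If $\|u_0\|_{M^q}\le R$ with $R\ge1$, then*
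$$
\|u(t)\|_{M^q}\le C\,(R+R^{2q+1}|t|)^{q+1}. \tag{1}
$$

**Theorem 2.** *For $q=1$ the solution is unique in $C(\mathbb R;M^1)$, and*
$$
\|u(t)\|_{L^\infty}\le C\,(R+R^3|t|). \tag{2}
$$

**Theorem 3.** *There is a datum $u_0$, bounded and holomorphic in a strip around $\mathbb R$, whose solution satisfies $\|u(t)\|_{L^\infty}\ge t$ for every $t\ge1$.*

In particular, global solutions exist for all data in $H^s_{\rm ul}$ with $s>1/2$, and for all data in $L^2(\mathbb R)+L^2(\mathbb T)$. Theorems 2 and 3 show that the maximal growth rate is exactly linear in every class between bounded analytic functions and $M^1$.

The condition $s>1$ for bounded solutions cannot be relaxed, because of dispersive blow-up [BS]. The datum $e^{-ix^2/4}(1+x^2)^{-1/2}$ lies in $W^{1,\infty}\cap L^2$, and its linear evolution has a logarithmic singularity at $t=1$. The Duhamel term is at most $C\int_0^1(1-\tau)^{-1/2}\|u(\tau)\|_{L^3}^3\,d\tau$, which is finite by the $L^{12}_tL^3_x$ Strichartz bound.

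### Method

The starting point is the treatment of Atkinson's formula [A] by Luger, Teschl and Wöhrer [LTW]. They trap the Weyl function in a small disk and identify its first correction as a Laplace transform of the potential. Their error depends only on the local total variation. It is therefore uniform in the base point, so a rough potential can be recovered by testing the formula in that variable.

Section 3 proves the analogue for the Zakharov–Shabat system: the angle between the two Weyl solutions controls the $M^q$ norm. The main new step, in Section 5, bounds this angle at time $t$ using only the initial datum. It is a maximum principle in the spectral parameter. It uses the unitarity of the transfer matrices on the real axis, which is special to the focusing sign.

Three other ideas are borrowed. Weyl asymptotics close to the real axis appear in [Ko, Z]. Spectral parameters along a horizontal line are used to measure modulation norms in [OW, K2]. The scalar normalization in Section 5 is analogous to that of Deift and Zhou [DZ].

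## 2. Preliminaries and local theory

Fix $q\in[1,2]$ and write $\langle k\rangle=1+|k|$. Implicit constants depend only on $q$ and fixed cutoffs, unless indicated otherwise. We use four elementary facts.

**(F1)** We have $\|m(D)\Pi_jf\|_\infty\lesssim\|m\|_{C^1(\{|\omega/2+j|\le2\})}\,\alpha_j(f)$. By Galilean invariance, for bounded $t$ the operator $e^{it\partial_x^2}$ is bounded on $L^\infty$ functions with spectrum in an interval of fixed length, uniformly in the position of the interval.

**(F2)** We have $\sup_x\|f\|_{L^2(x,x+1)}\lesssim\|f\|_{M^2}\le\|f\|_{M^q}$. To see this, multiply by a translate of a band-limited Schwartz function and use almost orthogonality.

**(F3)** For $\lambda\ge1$ let $f^\lambda(x)=\lambda^{-1}f(x/\lambda)$. Counting overlapping frequency intervals and using Hölder's inequality gives
$$
\|f^\lambda\|_{M^q}\lesssim\lambda^{-1/q}\|f\|_{M^q},\qquad \|f\|_{M^q}\lesssim\lambda^{1+1/q}\|f^\lambda\|_{M^q}.
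$$
The first bound also holds from $X^q(I)$ to $X^q(\lambda^2I)$ for the symmetry $u\mapsto\lambda^{-1}u(t/\lambda^2,x/\lambda)$ of (NLS).

**(F4)** For a sequence $a\ge0$ and $r=1,2$, let $a^{[r]}=a*\langle\cdot\rangle^{-r}$. Young's inequality gives
$$
\|a^{[2]}\|_{\ell^q}+\|a^{[1]}\|_{\ell^{2q}}\lesssim\|a\|_{\ell^q}.
$$
Neighbouring entries of $a^{[r]}$ are comparable, and $(a^{[2]})^{[2]}\lesssim a^{[2]}$.

Band-limited functions are dense in $X^q$, since $\Pi_{\le N}u:=\sum_{|k|\le N}\Pi_ku\to u$. For such functions define
$$
\mathcal N(u_1,u_2,u_3)(t)=\int_0^te^{i(t-\tau)\partial_x^2}(u_1\bar u_2u_3)(\tau)\,d\tau .
$$

**Lemma 4.** *If $0\in I\subset[-1,1]$, then $\|\mathcal N(u_1,u_2,u_3)\|_{X^q(I)}\lesssim\prod_i\|u_i\|_{X^q(I)}$.*

*Proof.* We use Hölder regularity in time, in the spirit of [G]. Fix $k_1,k_2,k_3$, and put $m=k_1-k_2$, $n=k_3-k_2$ and $v_i=e^{-it\partial_x^2}\Pi_{k_i}u_i$. On functions with spectra in these three bands, consider
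$$
B_\tau(f_1,f_2,f_3)=e^{-i\tau\partial_x^2}\big(e^{i\tau\partial_x^2}f_1\;\overline{e^{i\tau\partial_x^2}f_2}\;e^{i\tau\partial_x^2}f_3\big).
$$
By (F1), this operator is bounded from $(L^\infty)^3$ to $L^\infty$. Its symbol is $e^{i\tau\Phi}$, where $\Phi=2(\omega_1-\omega_2)(\omega_3-\omega_2)$.

Let $w(m,n)=1$ if $\min(|m|,|n|)<10$, and $w(m,n)=|mn|^{-1/2}$ otherwise. We claim that
$$
\Big\|\int_s^tB_\tau(v_1,v_2,v_3)\,d\tau\Big\|_\infty\lesssim w(m,n)\,|t-s|^{1/2}\prod_i\|v_i\|_{C^{1/2}L^\infty}. \tag{3}
$$
Put $\mu=|mn|$. The claim is immediate unless $|m|,|n|\ge10$ and $|t-s|\ge1/\mu$. In that case $1/\Phi$, smoothly cut off to the product of the bands, has derivatives of each order bounded by $O(1/\mu)$. Its inverse Fourier transform thus has $L^1$ norm $O(1/\mu)$. Hence the operators $\int_s^\tau B_{\tau'}\,d\tau'$ have norm $O(1/\mu)$.

Normalize the $v_i$, and cut $[s,t]$ into $O(\mu|t-s|)$ intervals of length at most $1/\mu$. Freezing the $v_i$ on each interval costs $O(|t-s|\mu^{-1/2})$ in total. Summation by parts bounds the frozen expression by $C\mu^{-1}(1+\mu|t-s|\mu^{-1/2})$. This proves (3).

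The output has spectrum within $O(1)$ of band $k_1-k_2+k_3$. It therefore remains to show, for nonnegative sequences, that
$$
\sum_{j,m,n}w(m,n)\,a_{j+m}b_jc_{j+n}d_{j+m+n}\lesssim\|a\|_{\ell^q}\|b\|_{\ell^q}\|c\|_{\ell^q}\|d\|_{\ell^{q'}} .
$$
For $q=1$ this follows from $w\le1$. For $q=2$ we may assume $|n|\le|m|$ by symmetry. Apply Cauchy–Schwarz to the pairs $a_{j+m}b_j$ and $c_{j+n}d_{j+m+n}$, and use $\sup_m\sum_{|n|\le|m|}w(m,n)<\infty$. Multilinear interpolation gives the remaining $q$. ∎

Duhamel's formula now reads $u=e^{it\partial_x^2}u_0+2i\mathcal N(u,u,u)$.

Write $f_n\rightsquigarrow f$ if the following three conditions hold:

- $(f_n)$ is bounded in $M^q$;
- $\sup_n\|f_n-\Pi_{\le N}f_n\|_{M^q}\to0$ as $N\to\infty$;
- $f_n\to f$ in $\mathcal S'$.

Then $\Pi_kf_n\to\Pi_kf$ locally uniformly, so $\|f\|_{M^q}\le\liminf\|f_n\|_{M^q}$. For $q=1$, also $f_n\to f$ locally uniformly. The notion is invariant under scaling.

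**Lemma 5.** *Solutions are unique in $X^q(I)$. There is $\delta_2>0$ such that data with $\|f\|_{M^q}\le\delta_2$ have solutions in $X^q([-1,1])$, with Lipschitz dependence on $f$. For such data, $f_n\rightsquigarrow f$ implies $u_n(t)\rightsquigarrow u(t)$ for $|t|\le1$.*

*Proof.* Existence and Lipschitz dependence follow from Lemma 4 by contraction. If two solutions agree at some time, rescaling makes both small on a unit interval starting at that time, by (F3). Lemma 4 then shows that they agree on that interval. The same holds backward in time, which proves uniqueness.

For the last claim, consider the $l$-th Picard iterate with datum $\Pi_{\le N}f_n$. It has spectrum in a compact set independent of $n$. By dominated convergence, it converges boundedly and pointwise to the corresponding iterate for $f$. As $l,N\to\infty$, it approximates $u_n$ in $X^q$, uniformly in $n$. ∎

## 3. Atkinson's formula and the modulation norm

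We recall standard facts; see [FT, HNT]. Schwartz data give global Schwartz solutions of (NLS). These belong to $X^q(I)$, so they are the solutions of Lemma 5. With $\sigma=\operatorname{diag}(1,-1)$ and $Q=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix}$, the system
$$
\psi_x=U\psi,\quad \psi_t=V\psi,\qquad U=-iz\sigma+Q,\quad V=-2iz^2\sigma+2zQ+i\sigma(Q_x-Q^2) \tag{4}
$$
is compatible. Its transfer matrices are entire in $z$, have determinant $1$, and are unitary for real $z$.

Throughout, $z=\xi+i\eta$ and $\theta=zx+2z^2t$. For $\eta>0$, (4) has the Weyl (Jost) solutions $\psi_\pm=e^{\pm i\theta}m_\pm$, where
$$
m_-\to(1,0)^T\ \text{ as }x\to-\infty,\qquad m_+\to(0,1)^T\ \text{ as }x\to+\infty .
$$
The $m_\pm$ are holomorphic in $z$ and satisfy $|m_\pm|\le1$. The determinant $a(z)=\det(m_-,m_+)$ is independent of $(t,x)$.

For a Schwartz potential $f$ with $a(z)\ne0$, define
$$
\mathcal A_f(x,z)=\log\|Y\sigma Y^{-1}\|,\qquad Y=(m_-,m_+).
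$$
This is unchanged when the columns of $Y$ are rescaled. If $\varphi\in(0,\pi/2]$ is the angle between the complex lines they span, then $\mathcal A_f=\log\cot(\varphi/2)\ge\cos\varphi$.

The Weyl functions are $s_-=m_{-,2}/m_{-,1}$ and $s_+=m_{+,1}/m_{+,2}$.

**Lemma 6.** *There is $\delta_1>0$ such that, if $f\in\mathcal S$ and $\|f\|_{M^q}\le\delta_1$, then $|s_\pm|\le\frac12$ for $\eta\ge1$, and*
$$
\|f\|_{M^q}\lesssim\Big\|\sup_x\mathcal A_f(x,k+i)\Big\|_{\ell^q_k}.
$$

*Proof.* Let $\delta=\|f\|_{M^q}$. The Riccati equations are
$$
s_-'=2izs_--\bar f-fs_-^2,\qquad s_+'=-2izs_++f+\bar fs_+^2,
$$
with $s_\pm(\pm\infty)=0$. Their linearizations are solved by the Laplace transforms
$$
s_-^0=-\int_{-\infty}^xe^{2iz(x-y)}\bar f(y)\,dy,\qquad s_+^0=-\int_x^\infty e^{2iz(y-x)}f(y)\,dy .
$$
By (F2), $\sup_x\int_x^{x+1}|f|\lesssim\delta$. For $\eta\ge1$, variation of constants and a continuity argument starting at $\pm\infty$ give
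$$
\|s_\pm\|_\infty\le2\|s^0_\pm\|_\infty\lesssim\delta,\qquad \|s_\pm-s^0_\pm\|_\infty\lesssim\delta\,\|s^0_\pm\|_\infty^2 . \tag{5}
$$
This is Atkinson's formula, with an error uniform in the base point.

Now take $z=k+i$. Then $s_+^0=-i(D+2z)^{-1}f$ and $\overline{s_-^0}=i(D+2\bar z)^{-1}f$. Hence $\|s_\pm^0\|_\infty\lesssim\alpha^{[1]}_k$ by (F1), and
$$
s_+^0+\overline{s_-^0}=-\frac{4}{(D+2k)^2+4}\,f .
$$
Invert this multiplier on band $k$, and note that $|s_++\overline{s_-}|\le2\cos\varphi$. With (5) we obtain
$$
\alpha_k\lesssim\sup_x\mathcal A_f(x,k+i)+\delta\,(\alpha_k^{[1]})^2 .
$$
By (F4), the last term has $\ell^q$ norm $O(\delta^3)$ and can be absorbed. ∎

## 4. Two tools

### A normal form near the real axis

Let $u_0\in\mathcal S$ with $\|u_0\|_{M^q}\le\delta_0$, where $\delta_0\le\delta_1$ is small. With $\alpha=\alpha(u_0)$, put
$$
\varepsilon_k=\alpha_k^{[2]}+(\alpha_k^{[1]})^2,\qquad \mathcal B_k=\{z:|\xi-k|\le2,\ |\eta|\le2\}.
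$$
By (F4), $\|\varepsilon\|_{\ell^q}\lesssim\delta_0$ and $\varepsilon_{k+1}\asymp\varepsilon_k$.

**Lemma 7.** *There are matrices $g_k(y,z)\in SL_2(\mathbb C)$, holomorphic in $z$ near $\mathcal B_k$ and unitary for real $z$, of the form*
$$
g_k=\frac{I+J}{\sqrt{1+pp^\sharp}},\qquad J=\begin{pmatrix}0&p\\-p^\sharp&0\end{pmatrix},\qquad |p|+|p^\sharp|\lesssim\alpha^{[1]}_k .
$$
*They tend to $I$ as $|y|\to\infty$, and $\|g_j^{-1}g_k-I\|\lesssim\varepsilon_k$ on $\mathcal B_j\cap\mathcal B_k$. At $t=0$, the substitution $\psi=g_k\phi$ turns $\psi'=U\psi$ into*
$$
\phi'=\big(-i(z-\vartheta_k(y))\sigma+\mathcal R_k(y,z)\big)\phi,\qquad \sup_y\int_y^{y+1}\|\mathcal R_k\|\lesssim\varepsilon_k, \tag{6}
$$
*where $\vartheta_k$ is real.*

*Proof.* Fix a real $\kappa\in C_c^\infty(-4,4)$ equal to $1$ on $[-3,3]$, and let $\kappa_k=\kappa(D/2+k)$. Set
$$
p=p_k(\cdot,z)=-i(1-\kappa_k)(D+2z)^{-1}u_0,\qquad p^\sharp(y,z)=\overline{p(y,\bar z)} .
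$$
By (F1), on $\mathcal B_k$ we have
$$
|p_k|\lesssim\alpha_k^{[1]},\qquad |\partial_zp_k|+|\kappa_ku_0|\lesssim\alpha_k^{[2]} .
$$
On $\mathcal B_j\cap\mathcal B_k$ we also have $|p_j-p_k|\lesssim\alpha_k^{[2]}$. This gives every claim except (6).

Let $Q_k$ be $Q$ with $u_0$ replaced by $\kappa_ku_0$. Then $J'=-2iz\sigma J+Q-Q_k$ and $J\sigma=-\sigma J$. Hence
$$
(I+J)^{-1}\big(U(I+J)-J'\big)=-iz\sigma+(I+J)^{-1}(QJ+Q_k).
$$
The scalar factor in $g_k$ removes the trace of this matrix. The traceless part of $QJ$ is
$$
\tfrac12(\bar u_0p-u_0p^\sharp)\sigma=i\vartheta_k\sigma+O\big(|u_0|\alpha_k^{[2]}\big),\qquad \vartheta_k=\operatorname{Im}\big(\bar u_0\,p_k(\cdot,k)\big).
$$
The remaining terms are $O(\|Q_k\|+|u_0|\,\|J\|^2)$. Thus $\|\mathcal R_k\|\lesssim(1+|u_0|)\varepsilon_k$, and (F2) gives (6). ∎

### A subharmonic measure of non-unitarity

For $Y\in SL_2(\mathbb C)$ let
$$
\Psi(Y)=\log\|Y\sigma Y^{-1}\|+\log\big(\tfrac12\|Y\|_{\rm HS}^2\big).
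$$
Both terms are nonnegative and vanish on $SU(2)$. Both are invariant under right multiplication by unitary diagonal matrices. If $Y(z)$ is holomorphic, then $\Psi(Y(z))$ is subharmonic.

The next lemma says that small diagonal errors cost only their square. This is what allows us to reach $q=1$.

**Lemma 8.** *Let $Y,B\in SL_2(\mathbb C)$, $\tilde Y=YB\operatorname{diag}(d,1/d)$ and $b=|\log|d||$. Then*
$$
\Psi(\tilde Y)\lesssim\Psi(Y)+\log(1+\|B-I\|)+\min(b,b^2),
$$
*and the same holds with $Y$ and $\tilde Y$ interchanged.*

*Proof.* We treat the two factors separately. Since $\|B^{-1}-I\|=\|B-I\|$, this also proves the reversed inequality.

Let $s=\log\|Y\|$. The first term of $\Psi(Y)$ is at most $2s$. The second equals $\log\cosh2s\asymp\min(s,s^2)$. A diagonal factor leaves the first term unchanged and changes $s$ by at most $b$, as required.

The factor $B$ changes $s$ by at most $c=\log(1+\|B-I\|)$. This controls the second term, and it controls the first if $\max(s,c)\ge1$. If $s,c\le1$, use $\|YB\sigma B^{-1}Y^{-1}\|\le\|Y\sigma Y^{-1}\|+O(c)$. ∎

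## 5. The main estimate

**Proposition 9.** *There are $\delta_0>0$ and $T_0\ge1$ with the following property. Let $u$ be a Schwartz solution with $\|u_0\|_{M^q}\le\delta_0$, and let $T\ge T_0$. Then there is a sequence $E\ge0$ with $\|E\|_{\ell^q}\lesssim T$ such that*
$$
\mathcal A_{u(t)}(x,z)\lesssim\sum_jE_j\,\frac{\eta}{\eta^2+(\xi-j)^2}\qquad(|t|\le T,\ x\in\mathbb R,\ \eta\ge1).
$$

*Proof.* Put
$$
e_k=T\varepsilon_k+(\varepsilon_k^{[1]})^2,\qquad E=e^{[2]}\ge e .
$$
By (F4), $\|E\|_{\ell^q}\lesssim T$.

Let $h$ be the piecewise linear function with $h(k)=C_1\varepsilon_k+1/T$ for $k\in\mathbb Z$, and let
$$
\Omega=\{z:\eta>h(\xi)\}.
$$
The constant $C_1$ is fixed in Step 1, and a constant $K\ge2$ is fixed in Step 5. Neither depends on $\delta_0$ or $T_0$. We choose $\delta_0$ and $T_0$ last, so that $Kh\le1$.

Fix $(t,x)$ with $|t|\le T$. Write $[\xi]$ for the nearest integer to $\xi$, rounding ties up.

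**Step 1: trapping the Weyl solutions at time zero.** For $z\in\overline\Omega\cap\mathcal B_k$, write
$$
m_-(0,y,z)=c_-\,g_k\binom1{r_-},\qquad m_+(0,y,z)=c_+\,g_k\binom{r_+}1 . \tag{7}
$$
By (6), with $\mathcal R=\mathcal R_k$,
$$
r_-'=2i(z-\vartheta_k)r_-+\mathcal R_{21}+(\mathcal R_{22}-\mathcal R_{11})r_--\mathcal R_{12}r_-^2,\qquad r_-(-\infty)=0 .
$$
As long as $|r_-|\le1$, variation of constants gives $|r_-|\lesssim\varepsilon_k/\eta$. The same argument applies to $r_+$. Since $\eta\gtrsim C_1\varepsilon_k+1/T$, a large choice of $C_1$ gives, for all $y$,
$$
|r_\pm|\le\tfrac14,\qquad |r_\pm|\lesssim T\varepsilon_k . \tag{8}
$$

Together with Lemma 6, this shows that $|s_\pm|\le\frac12$ at time zero on all of $\overline\Omega$. At time zero we also have
$$
m_{-,1}=\exp\int_{-\infty}^yu_0s_-,\qquad m_{+,2}=\exp\int_y^\infty\bar u_0s_+,\qquad a=m_{-,1}m_{+,2}(1-s_-s_+).
$$
So $\log|a(z)|$ and
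$$
F(y,z):=\log|m_{-,1}(0,y,z)|
$$
are bounded and continuous on $\mathbb R\times\overline\Omega$, and harmonic in $z\in\Omega$. These bounds depend on $\|u_0\|_{L^1}$, and we use them only qualitatively.

For $z\in\overline\Omega\cap\mathcal B_k$, (7) and (8) give $F=\log|c_-|+O(T\varepsilon_k)$. Moreover $(\log|c_-|)'=\operatorname{Re}(\mathcal R_{11}+\mathcal R_{12}r_-)$. Therefore
$$
|F(y,z)-F(y',z)|\lesssim\varepsilon_k\,(T+|y-y'|). \tag{9}
$$

**Step 2: a harmonic normalization.** Let $\operatorname{hm}(z,\cdot)$ be harmonic measure in $\Omega$, and let $\Gamma_j=\{\zeta\in\partial\Omega:[\operatorname{Re}\zeta]=j\}$. The harmonic measure of $[j-1,j+1]$ in the upper half-plane is bounded below on $\Gamma_j$. The maximum principle gives
$$
\operatorname{hm}(z,\Gamma_j)\lesssim\int_{j-1}^{j+1}\frac{\eta\,d\xi'}{\eta^2+(\xi-\xi')^2}. \tag{10}
$$

A linear wave with spectral parameter $\xi$ that reaches $(t,x)$ starts from
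$$
y(\xi)=x+4t\xi .
$$
Let $\ell$ be the bounded harmonic function in $\Omega$ with the continuous boundary values $F(y(\operatorname{Re}\zeta),\zeta)$. For $z\in\overline\Omega$,
$$
F(y(\xi),z)-\ell(z)=\int_{\partial\Omega}\big[F(y(\xi),\zeta)-F(y(\operatorname{Re}\zeta),\zeta)\big]\operatorname{hm}(z,d\zeta).
$$
Let $k=[\xi]$. By (9), the integrand is $O(T\varepsilon_j\langle j-k\rangle)$ on $\Gamma_j$. By (10), $\operatorname{hm}(z,\Gamma_j)\lesssim\eta\langle j-k\rangle^{-2}$ when $|j-k|\ge2$. Hence
$$
|F(y(\xi),z)-\ell(z)|\lesssim T\varepsilon_k+T\eta\,\varepsilon_k^{[1]} . \tag{11}
$$

**Step 3: the function to be estimated.** Let $P(y,z)$ be the transfer matrix of (4) from $(0,y)$ to $(t,x)$. Define matrices of determinant one by
$$
Y(z)=\big(e^{-\ell}m_-,\ e^{\ell}a^{-1}m_+\big)(t,x,z)\qquad(z\in\overline\Omega),
$$
$$
Z(z)=P(y(\xi),z)\,g_{[\xi]}(y(\xi),z)\qquad(0<\eta\le1).
$$
Put
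$$
H(z)=\begin{cases}\Psi(Y(z)),&z\in\overline\Omega,\\ \Psi(Z(z)),&0<\eta<h(\xi).\end{cases}
$$
On $\overline\Omega$, the function $H$ is bounded and continuous, and $H\ge\mathcal A_{u(t)}(x,\cdot)$. It is subharmonic in $\Omega$, because replacing $\ell$ by a holomorphic function with real part $\ell$ does not change $\Psi(Y)$.

The function $H$ is also bounded below the graph of $h$. Along the segment from $(0,y(\xi))$ to $(t,x)$, the coefficient matrix of (4) is $V-4\xi U$, whose Hermitian part is $2i\eta Q$. Therefore
$$
\|P(y(\xi),z)\|\le\exp\big(2\eta T\|u\|_{L^\infty([-T,T]\times\mathbb R)}\big).
$$
Again we use only that this bound is finite.

**Step 4: local comparison with a holomorphic frame.** Fix $\xi_0\in\mathbb R$. Put $k=[\xi_0]$, $y_0=y(\xi_0)$ and $\rho=Kh(\xi_0)\le1$, and consider the half-disk
$$
G=\{|z-\xi_0|<\rho,\ \eta>0\}\subset\mathcal B_k .
$$
Let $\Theta(y,z)=z(x-y)+2z^2t$, and note that $\Theta(y(\xi),z)$ is real. Define
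$$
W(z)=P(y_0,z)\,g_k(y_0,z)\,e^{i\Theta(y_0,z)\sigma},\qquad w=\Psi(W).
$$
The matrix $W$ is holomorphic near $\overline G$ and unitary for real $z$. So $w$ is subharmonic in $G$, continuous on $\overline G$, and zero on the diameter. We claim that
$$
H\le Cw+C_Ke_k,\qquad w\le CH+C_Ke_k\qquad\text{on }\overline G\cap\{\eta>0\}, \tag{12}
$$
where **$C$ is independent of $K$**. Fix $z$ in this set, and put $y=y(\xi)$ and $j=[\xi]$.

*Comparison of $W$ and $Z$.* Let $S$ be the transfer matrix of (6) from $y_0$ to $y$. Put
$$
S_0=\exp\Big(-i\sigma\int_{y_0}^y(z-\vartheta_k)\Big),\qquad B_0=SS_0^{-1}.
$$
We have $P(y_0)g_k(y_0)=P(y)g_k(y)S$ and $\Theta(y_0,z)=\Theta(y,z)+z(y-y_0)$. It follows that
$$
W=Z\,(g_j^{-1}g_k)(y)\,B_0\,\Delta,
$$
with $\Delta$ unitary and diagonal.

Let $L=|y-y_0|$, so that $L\le4T\rho\le4T$. The Dyson series and Gronwall's inequality give, respectively,
$$
\log(1+\|B_0-I\|)\lesssim e^{2\eta L}\,T\varepsilon_k,\qquad \log\|B_0\|\lesssim\eta L+T\varepsilon_k .
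$$
Here $\eta L\le4T\rho\lesssim_K1+T\varepsilon_k$. Use the first bound if $T\varepsilon_k\le1$, and the second otherwise. In both cases $\log(1+\|B_0-I\|)\lesssim_KT\varepsilon_k$. By Lemmas 7 and 8, (12) holds with $\Psi(Z)$ in place of $H$.

*Comparison of $Y$ and $Z$.* Suppose now that $z\in\overline\Omega$. We have
$$
m_\pm(t,x)=e^{\mp i\Theta(y,z)}P(y)\,m_\pm(0,y).
$$
Use (7) with index $j$. Since $a=c_-c_+(1-r_-r_+)$, we get $Y=ZB\operatorname{diag}(d,1/d)$ with
$$
B=\frac1{\sqrt{1-r_-r_+}}\begin{pmatrix}1&r_+\\r_-&1\end{pmatrix},\qquad d=e^{i\Theta(y,z)-\ell(z)}\,c_-\sqrt{1-r_-r_+}.
$$
By (8), $\|B-I\|\lesssim T\varepsilon_k$. By (11) and $T\eta\lesssim_K1+T\varepsilon_k$,
$$
b:=|\log|d||\le|F(y,z)-\ell(z)|+CT\varepsilon_k\lesssim_KT\varepsilon_k+\varepsilon_k^{[1]} .
$$
Thus $\min(b,b^2)\lesssim_Ke_k$, and Lemma 8 completes the proof of (12).

**Step 5: the maximum principle.** For $\nu>0$ let
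$$
A_\nu=\sup_{0<\eta\le h(\xi)}\frac{H(z)}{E_{[\xi]}+\nu},
$$
which is finite by Step 3. Since $H$ is bounded and subharmonic in $\Omega$,
$$
H(z)\le A_\nu\sum_j(E_j+\nu)\operatorname{hm}(z,\Gamma_j),\qquad z\in\Omega. \tag{13}
$$
By (10) and $E^{[2]}\lesssim E$, it follows that $H(z)\lesssim A_\nu(E_{[\xi]}+\nu)$ throughout $0<\eta\le1$.

Take $z_0=\xi_0+i\eta_0$ with $0<\eta_0\le h(\xi_0)$, and form $G$ and $w$ as in Step 4. Seen from $z_0$, the circular arc of $\partial G$ has harmonic measure $\frac4\pi\arctan(\eta_0/\rho)\le2/K$ in $G$. Since $w$ vanishes on the diameter, two uses of (12) give
$$
H(z_0)\le\frac{2C}K\sup_{\rm arc}w+C_Ke_k\le\Big(\frac{C'}KA_\nu+C_K'\Big)(E_k+\nu),
$$
with $C'$ independent of $K$.

Fix $K\ge2C'$. Taking the supremum over $z_0$ gives $A_\nu\le2C'_K$. Now let $\nu\to0$ in (13), and apply (10) for $\eta\ge1$. ∎

## 6. Proof of Theorems 1 and 2

**Bounds for Schwartz solutions.** First suppose that $\|u_0\|_{M^q}\le\delta_0$ and $T\ge T_0$. Scaling gives $\mathcal A_{f^\lambda}(x,z)=\mathcal A_f(x/\lambda,\lambda z)$. So for $|t|\le T$ and $\lambda\ge1$, Proposition 9 yields
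$$
\sup_x\mathcal A_{u(t)^\lambda}(x,k+i)\lesssim\sum_j\lambda^{-1}\langle k-j/\lambda\rangle^{-2}E_j .
$$
The kernel on the right has norm $O(1/\lambda)$ on $\ell^1$ and $O(1)$ on $\ell^\infty$. Hence it has norm $O(\lambda^{-1/q})$ on $\ell^q$. By Lemma 6,
$$
\|u(t)^\lambda\|_{M^q}\le\delta_1\quad\Longrightarrow\quad\|u(t)^\lambda\|_{M^q}\le CT\lambda^{-1/q}.
$$
Choose $\lambda=(C_2T)^q$ with $C_2$ large. Then the last bound is at most $\delta_1/2$, and the hypothesis holds at $t=0$ by (F3). By continuity in $t$, it holds for all $|t|\le T$.

For a Schwartz datum with $\|u_0\|_{M^q}\le R$, first rescale by $\mu=(CR)^q$ to make the norm at most $\delta_0$. Then apply the preceding argument with $T=T_0+\mu^2|t|$. We obtain
$$
\|u(t)^\Lambda\|_{M^q}\le\delta_1,\qquad \Lambda=\mu\,(C_2T)^q\lesssim(R+R^{2q+1}|t|)^q .
$$
Now (F3) gives (1). For $q=1$ we have $\|u(t)\|_\infty=\Lambda\|u(t)^\Lambda\|_\infty\le\Lambda\delta_1$, which is (2).

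**General data.** Let $\|u_0\|_{M^q}\le R$. Choose $\phi\in\mathcal S$ with $\phi(0)=1$ and spectrum in $[-1,1]$, and put
$$
f_n=\phi(\cdot/n)\,\Pi_{\le n}u_0\in\mathcal S .
$$
Then $\alpha_k(f_n)\lesssim\sum_{|j-k|\le2}\alpha_j(u_0)$. Hence $\|f_n\|_{M^q}\lesssim R$ and $f_n\rightsquigarrow u_0$. The corresponding Schwartz solutions $u_n$ obey (1), and (2) if $q=1$, uniformly in $n$.

Given a compact time interval, one fixed rescaling makes $\|u_n(t)\|_{M^q}\le\delta_2$ on the whole rescaled interval, for all $n$. Apply Lemma 5 on successive unit intervals. At each step the limit again has norm at most $\delta_2$, by lower semicontinuity.

This produces a solution $u$ on the given interval with $u_n(t)\rightsquigarrow u(t)$, so (1) and (2) pass to the limit. Uniqueness is part of Lemma 5.

Now that (1) holds for all data, the same rescaling and iteration give Lipschitz dependence on bounded sets. They also show that the flow $\Phi_t$ satisfies
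$$
f_n\rightsquigarrow f\quad\Longrightarrow\quad\Phi_tf_n\rightsquigarrow\Phi_tf\qquad(t\in\mathbb R). \tag{14}
$$

Finally, $M^1$ is an algebra on which $e^{it\partial_x^2}$ is bounded, locally uniformly in $t$. Gronwall's inequality therefore gives uniqueness in $C(\mathbb R;M^1)$. ∎

## 7. Proof of Theorem 3

It is known that $N$ synchronized solitons produce a peak of height proportional to $N$; see, for example, [GGJ]. We need such a collision at time $T\approx N$, from a datum whose analytic norm is bounded independently of $N$.

**Lemma 10.** *There are absolute constants $L,C,\rho>0$ with the following property. For every $T\ge1$ there is $f_T\in\mathcal S$, holomorphic in $|\operatorname{Im}x|<\rho$, such that*
$$
|f_T(x)|\le Ce^{-\frac12\operatorname{dist}(\operatorname{Re}x,\,[0,2LT])}\ \text{ in this strip},\qquad |(\Phi_Tf_T)(0)|\ge2T .
$$

*Proof.* We use the classical $N$-soliton formula [FT, BJM], in polynomial form. Let $z_j=\xi_j+i\eta_j$, $1\le j\le N$, be distinct points of the upper half-plane, and put
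$$
B_j=\exp\big(2iz_jx+4iz_j^2(t-T)\big).
$$
There is a unique matrix polynomial $\mathcal P(z)=z^NI+z^{N-1}\mathcal P_1+\cdots$ whose columns satisfy
$$
\mathcal P^{(1)}(z_j)=B_j\,\mathcal P^{(2)}(z_j),\qquad \mathcal P^{(2)}(\bar z_j)=-\bar B_j\,\mathcal P^{(1)}(\bar z_j),
$$
and $u=2i(\mathcal P_1)_{12}$ is a Schwartz solution of (NLS).

At $(t,x)=(T,0)$ all $B_j$ equal $1$. Then $\mathcal P$ acts as $\prod(z-z_j)$ on $(1,-1)^T$, and as $\prod(z-\bar z_j)$ on $(1,1)^T$. Hence
$$
|u(T,0)|=2\sum_j\eta_j .
$$

*Choice of the eigenvalues.* Take $N=\lceil T\rceil$ and $\eta_j=1+\{j\sqrt2\}$, where the braces denote the fractional part. Then $|u(T,0)|\ge2T$, and
$$
|\eta_j-\eta_l|\ge\frac1{4|j-l|}\qquad(j\ne l).
$$
For any real $\xi_1,\dots,\xi_N$,
$$
0<G_{jl}:=\log\Big|\frac{z_j-\bar z_l}{z_j-z_l}\Big|\le\log\frac4{|\eta_j-\eta_l|}.
$$
In a block of $n+1$ consecutive indices containing $j$, the $\eta_l$ are $1/(4n)$-separated. So the $r$-th nearest to $\eta_j$ is at distance at least $r/(8n)$, and
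$$
\sum_{l\in\text{block},\ l\ne j}G_{jl}\le\sum_{r=1}^n\log\frac{32n}r\le5n . \tag{15}
$$

Let $L\ge10$ and $S_j=\sum_{l<j}G_{jl}-\sum_{l>j}G_{jl}$. By (15), $|S_j|\le5N$. The continuous map
$$
(\xi_j)_j\longmapsto\Big(\frac{2\eta_jLj-S_j}{8\eta_jT}\Big)_j
$$
therefore sends $[-L,L]^N$ into itself. By Brouwer's theorem we can choose $|\xi_j|\le L$ with
$$
8\xi_j\eta_jT+S_j=2\eta_jLj\qquad\text{for all }j. \tag{16}
$$
This places the $j$-th soliton near $Lj$ at time zero. Set $f_T=u(0)$.

*A well-conditioned system for $f_T$.* Fix $t=0$ and $x\in\mathbb R$. Let $m$ be the number of indices $j$ with $Lj\le x$. Put
$$
(\zeta_j,\tilde B_j)=\begin{cases}(z_j,\ B_j),&j\le m,\\(\bar z_j,\ -1/\bar B_j),&j>m.\end{cases}
$$
Expand in partial fractions:
$$
\frac{\mathcal P_{11}}{\prod(z-\zeta_j)}=1+\sum_j\frac{X_j}{z-\zeta_j},\qquad \frac{\mathcal P_{12}}{\prod(z-\bar\zeta_j)}=\sum_j\frac{Y_j}{z-\bar\zeta_j}.
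$$
Then $f_T(x)=2i\sum_jY_j$, and the interpolation conditions become
$$
X_j=c_j\sum_l\frac{Y_l}{\zeta_j-\bar\zeta_l},\qquad Y_j=-\bar c_j\Big(1+\sum_l\frac{X_l}{\bar\zeta_j-\zeta_l}\Big), \tag{17}
$$
where
$$
c_j=\tilde B_j\,\frac{\prod_l(\zeta_j-\bar\zeta_l)}{\prod_{l\ne j}(\zeta_j-\zeta_l)} .
$$
Since $\log|B_j|=-2\eta_jx+8\xi_j\eta_jT$, equation (16) gives
$$
\log\frac{|c_j|}{2\eta_j}=-2\eta_j|x-Lj|+2\sum_{l\in I_j}G_{jl}.
$$
Here $I_j=\{l:j<l\le m\}$ for $j\le m$, and $I_j=\{l:m<l<j\}$ for $j>m$. In both cases $|x-Lj|\ge L\,\#I_j$. So (15) yields
$$
|c_j|\le4e^{-|x-Lj|}. \tag{18}
$$

Let $j_*$ minimize $|x-Lj|$, and put $w_j=\langle j-j_*\rangle$. Then
$$
|x-Lj|\ge\max\big(|x-Lj_*|,\ \tfrac L2|j-j_*|\big),\qquad |\zeta_j-\bar\zeta_l|^{-1}\le4w_jw_l .
$$
We use the norm $\sum_jw_j(|X_j|+|Y_j|)$ and write (17) as
$$
(I+\mathcal K_*+\mathcal K')(X,Y)=(0,-\bar c),
$$
where $\mathcal K_*$ contains the two rows with index $j_*$. By (18),
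$$
\|\mathcal K_*\|\lesssim1,\qquad \|\mathcal K'\|\lesssim\sum_{j\ne j_*}w_j^2|c_j|\lesssim e^{-L/2}.
$$
The matrix $I+\mathcal K_*$ is block triangular. Its only nontrivial diagonal block is $2\times2$, with determinant $1+|c_{j_*}|^2/(4\eta_{j_*}^2)\ge1$. Its inverse is therefore bounded by an absolute constant. Fix $L$ large, so that the same holds for $I+\mathcal K_*+\mathcal K'$. The right-hand side has norm $O(e^{-|x-Lj_*|/2})$.

Finally, replace $x$ by $x+v$, keeping $m$ fixed. This multiplies $c_j$ by $e^{2i\zeta_jv}$, and $\bar c_j$ by $e^{-2i\bar\zeta_jv}$. Since $|\zeta_j|\le L+2$, the system stays uniformly invertible for complex $|v|<\rho$, with $\rho$ absolute. Its solution is holomorphic in $v$ and obeys the same bound. This gives the required extension of $f_T$. ∎

*Proof of Theorem 3.* Enumerate the rationals in $[1,\infty)$ as $T_1,T_2,\dots$. We choose points $x_n$ so that the intervals $x_n+[0,2LT_n]$ are disjoint, and put
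$$
F_n=\sum_{i\le n}f_{T_i}(\cdot-x_i).
$$
By Lemma 10, all such sums and their translates are holomorphic and uniformly bounded in the strip. They therefore satisfy $\alpha_k\lesssim\langle k\rangle^{-2}$ uniformly. For these functions, locally uniform convergence implies $\rightsquigarrow$ in $M^1$.

We arrange inductively that
$$
|(\Phi_{T_i}F_n)(x_i)|>T_i\qquad(i\le n). \tag{19}
$$
As $x_n\to+\infty$, we have $F_n\rightsquigarrow F_{n-1}$ and $F_n(\cdot+x_n)\rightsquigarrow f_{T_n}$. By (14), translation invariance and Lemma 10, every sufficiently large $x_n$ satisfies (19).

Let $u_0=\lim F_n$. This function is bounded and holomorphic in the strip, and $F_n\rightsquigarrow u_0$. By (14) and (19), $\|u(t)\|_\infty\ge t$ for every rational $t\ge1$. Since $u\in C(\mathbb R;L^\infty)$, the inequality holds for all $t\ge1$. ∎
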